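\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hb}{\overline{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharpness for directed polymers on groups and transitive graphs]{Sharpness of the phase transition for directed polymers on groups and transitive graphs}
\author{Claude}
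\date{Autonomous unpublished manuscript}

\begin{abstract}
Junk and Lacoin have shown that the critical points for strong and very strong disorder coincide for directed polymers on $\Z^d$. We prove this for the simple random walk on every vertex-transitive graph, and for random walks on arbitrary countable groups under a mild tail condition. We also show that, unlike on $\Z^d$, strong disorder holds at the critical point on every Cayley graph of superpolynomial growth.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We study directed polymers in random environment on a general homogeneous space. Let $(X=(X_k)_{k\ge0},\mathbf P)$ be a Markov chain on a countable set $V$, started at $o\in V$, with transition matrix $P$ and $n$-step transition probabilities $p_n(x,y)$. The main example is the simple random walk on a Cayley graph. The environment $((\omega_{k,x})_{(k,x)\in\N\times V},\P)$ consists of independent copies of a non-constant random variable $\omega$ such that
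\begin{equation}\label{eq:expmom}
 e^{\lambda(\beta)}:=\E[e^{\beta\omega}]<\infty\quad\text{for all }\beta\in\R.
\end{equation}
For $\beta\ge0$, let $\eta_{k,x}:=e^{\beta\omega_{k,x}-\lambda(\beta)}$, and define the pinned and free partition functions by
\[
 W_{n,y}:=\mathbf E\Big[\prod_{k=1}^n\eta_{k,X_k};X_n=y\Big]
 \qquad\text{and}\qquad W_n:=\sum_{y\in V}W_{n,y}.
\]
The sequence $(W_n)$ is a positive martingale for $\F_n:=\sigma(\omega_{k,x}\colon k\le n,x\in V)$, and we call its limit $W_\infty$. One speaks of \emph{weak disorder} if $\P(W_\infty>0)>0$, of \emph{strong disorder} otherwise, and of \emph{very strong disorder} if $\limsup_n n^{-1}\log W_n<0$ almost surely. This leads to two critical points,
\[
 \beta_c:=\sup\{\beta\colon\text{weak disorder holds}\}
 \ \le\ \bar\beta_c:=\inf\{\beta\colon\text{very strong disorder holds}\}.
\]
We refer to \cite{CSY03,CY06} for their meaning in terms of the polymer path, and to \cite{CSZ21} for a systematic study of the model on general graphs.

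The transition is called sharp if $\beta_c=\bar\beta_c$. For multiplicative cascades, where paths never meet again once they have separated, both points are explicit and sharpness goes back to \cite{KP76}. On $\Z^d$, it was conjectured in \cite{CH06,CY06} and proved by Junk and Lacoin \cite{JL24,JL25}, for all walks whose steps have a finite moment of some positive order. Their proof looks for one exceptionally favorable piece of the environment and pays for its location by a union bound. This is affordable because the walk essentially visits only polynomially many sites. To our knowledge, the question has remained open on transitive graphs of superpolynomial growth.

\smallskip In this paper we prove sharpness with no assumption on the growth. Our starting point is the idea of Junk \cite{J22} and of Fukushima and Junk \cite{FJ23}: stop $W_n$ when it first exceeds a level, control the overshoot, and restart the polymer with Jensen's inequality. They used it to prove $L^p$-boundedness in weak disorder. We apply it at finite times in \emph{strong} disorder. There it shows that a single number, the entropy $\E[W_n\log W_n]$, controls both the moments of $W_n$ and the peaks of the pinned partition function. Unlike these two quantities, the entropy is easy to compare at different temperatures.

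\section{Main results}
\label{sec:result}

Let $H(n):=-\sum_yp_n(o,y)\log p_n(o,y)$ denote the entropy of $X_n$. We work under the following assumption on the walk.

\begin{condition}\label{cond:1}
The matrix $P$ is doubly stochastic and invariant under a group $\Gamma$ acting transitively on $V$, and
\begin{equation}\label{eq:renyi}
 \sum_{y}P(o,y)^\alpha<\infty\quad\text{for some }\alpha\in(0,1).
\end{equation}
Moreover, either $\inf_{n\ge1}H(n)/n>0$, or the mass transport principle holds, that is,
\begin{equation}\label{eq:MT}
 \sum_yF(o,y)=\sum_yF(y,o)\quad\text{for every $\Gamma$-invariant }F\colon V^2\to[0,\infty].
\end{equation}
\end{condition}

This is satisfied by the simple random walk on every connected, locally finite, vertex-transitive graph. It is also satisfied by every random walk on a countable group for which \eqref{eq:renyi} holds, and in particular by the walks on $\Z^d$ treated in \cite{JL25}. We verify these claims in Section~\ref{sec:cond}.

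\begin{theorem}\label{thm:main}
Assume \eqref{eq:expmom} and Condition~\ref{cond:1}. For every $\beta>\beta_c$, there exist $t\in(0,1)$ and $c>0$ such that $\E[W_n^t]\le e^{-cn}$ for all large $n$. In particular, $\beta_c=\bar\beta_c$. Furthermore, $\beta_c$ is the supremum of those $\beta\geq0$ for which
\begin{equation}\label{eq:star}
 \sum_y\E\big[W_{n,y}\log W_{n,y}\big]\le0\quad\text{for all }n\in\N.
\end{equation}
\end{theorem}

The behavior at $\beta_c$ does depend on the geometry. Let $\sigma^2=\sigma^2(\beta)$ be the variance of $\eta:=e^{\beta\omega-\lambda(\beta)}$, and let
\[
 \beta_2:=\sup\Big\{\beta>0\colon\sigma^2(\beta)\sum_{n\ge1}\sum_yp_n(o,y)^2<1\Big\},\qquad\sup\emptyset:=0.
\]
For $\beta<\beta_2$, the usual expansion of the second moment shows that $(W_n)$ is bounded in $L^2$. Hence $\beta_2\le\beta_c$.

\begin{theorem}\label{thm:crit}
Assume \eqref{eq:expmom}, Condition~\ref{cond:1} and $\beta_c<\infty$.
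\begin{enumerate}
\item[(i)] If $\liminf_nH(n)/\log n<\infty$ and $\beta_c>\beta_2$, then weak disorder holds at $\beta_c$.
\item[(ii)] If $P$ is symmetric, \eqref{eq:MT} holds and $\sup_yp_n(o,y)=O(n^{-K})$ for every $K$, then strong disorder holds at $\beta_c$.
\end{enumerate}
\end{theorem}

\begin{remark}
On $\Z^d$, part (i) is contained in \cite{JL25}, where it is shown that strong disorder at some $\beta>\beta_2$ implies very strong disorder at the same $\beta$. Part (ii) applies to the simple random walk on every Cayley graph of superpolynomial growth. Since the free energy $\lim_nn^{-1}\log W_n$ is continuous in $\beta$, disorder is then strong but not very strong at $\beta_c$. This is why our proof has to compare different temperatures.
\end{remark}

\begin{remark}
The inequality in \eqref{eq:star} for a given $n$ says that the multiplicative cascade with weights $(W_{n,y})_y$ is at or below its critical point. These cascades were used in \cite{CV06} to bound the free energy. Theorem~\ref{thm:main} shows that they also determine the weak disorder threshold. Taking $n=1$, we see that $\beta_c<\infty$ whenever $\omega$ is unbounded from above.
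\end{remark}

\section{Consequences of the overshoot bound}
\label{sec:overshoot}

From now on, \eqref{eq:expmom} and Condition~\ref{cond:1} are in force. We regard functions on $V$ as row vectors, and write $|\cdot|_p$ for the norm of $\ell^p(V)$ and $\|\cdot\|_p$ for that of $L^p(\P)$. Since $P$ is doubly stochastic, $|vP|_p\le|v|_p$ and $H$ is non-decreasing. By \eqref{eq:renyi} and transitivity, $H$ is finite and subadditive. We set $v_n(y):=W_{n,y}$ and
\[
 Z_{m,n}(x,y):=\mathbf E_x\Big[\prod_{k=1}^{n-m}\eta_{m+k,X_k};X_{n-m}=y\Big],
\]
where $\mathbf E_x$ refers to the walk started at $x$. Thus $v_n=v_mZ_{m,n}$. The letters $c,C$ stand for positive constants which may vary between occurrences.

We recall three standard facts.
\begin{itemize}
\item Weak disorder is equivalent to the uniform integrability of $(W_n)$. Indeed, by Fatou's lemma $W_\infty$ is at least $\sum_yW_{n,y}W_\infty^{n,y}$, where $W_\infty^{n,y}$ is the limit for the polymer started at $(n,y)$. The two sides have the same mean, so they are equal. Hence $\E[W_\infty\mid\F_n]=\E[W_\infty]W_n$, and letting $n\to\infty$ gives $\E[W_\infty]\in\{0,1\}$.
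\item The expectation of a function that is convex in each weight $\eta_{k,x}$ separately is non-decreasing in $\beta$, cf.~\cite{CY06}. Indeed, for convex $\varphi$, the derivative $\partial_\beta\E[\varphi(\eta)]$ is the covariance of $\varphi'(\eta)$ and $\omega$ under $\eta\,\mathrm d\P$, which is non-negative. In particular, weak disorder holds for all $\beta<\beta_c$.
\item The size-biased environment has a spine representation, see \cite{B04}. Let $\Q$ be the law of $(\omega,X)$ under which $X$ has law $\mathbf P$ and, given $X$, the $\omega_{k,x}$ are independent, with law tilted by $\eta$ if $x=X_k$ and unchanged otherwise. We also write $\Q[\,\cdot\,]$ for the expectation. Then $\Q(A,X_n=y)=\E[W_{n,y};A]$ for $A\in\F_n$.
\end{itemize}
Along the spine, we define
\[
 S(m,n):=\log Z_{m,n}(X_m,X_n),\qquad\text{so that}\qquad S(l,n)\ge S(l,m)+S(m,n)
\]
for $l\le m\le n$. Let $\G_n:=\sigma(\F_n,X_0,\dots,X_n)$. By transitivity, for a finite $(\G_n)$-stopping time $T$, the array $(S(T+m,T+n))_{m\le n}$ is independent of $\G_T$ under $\Q$ and has the same law as $(S(m,n))_{m\le n}$. Note that the left-hand side of \eqref{eq:star} equals $\Q[S(0,n)]$.

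\smallskip For $u>1$, let $\tau=\tau(u):=\inf\{n\colon W_n\ge u\}$. We also set
\[
 \Delta_k:=W_k-W_{k-1},\qquad s_k^2:=\E[\Delta_k^2\mid\F_{k-1}]=\sigma^2|v_{k-1}P|_2^2.
\]
The first lemma is the form of the overshoot bound of \cite{FJ23} that we need. It is weaker than the conditional bound proved there, and in return it needs no regularity of the tail of $\omega$. See \cite{JLtail} for another way of removing that assumption.

\begin{lemma}\label{lem:overshoot}
For every $\beta_+<\infty$, there exists $C_1\ge1$ such that, for all $\beta\le\beta_+$, $u>1$ and $n\in\N$,
\[
 \E\big[W_{\tau\wedge n}^2\big]=1+\E\Big[\sum_{k\le\tau\wedge n}s_k^2\Big]\le C_1u
 \qquad\text{and}\qquad \E\big[W_{\tau\wedge n}^3\big]\le C_1u^2.
\]
\end{lemma}

\begin{proof}
We have $\Delta_k=\sum_x(v_{k-1}P)(x)(\eta_{k,x}-1)$, and $|v_{k-1}P|_1<u$ on $\{\tau\ge k\}$. Hence, on this event,
\[
 \E[\Delta_k^4\mid\F_{k-1}]\le3s_k^4+\E[(\eta-1)^4]\,|v_{k-1}P|_4^4\le\kappa u^2s_k^2,
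\]
where $\kappa:=\sup_{0<\beta\le\beta_+}(3\sigma^2+\sigma^{-2}\E[(\eta-1)^4])$ is finite by \eqref{eq:expmom}. With $K:=\sqrt{2\kappa}$, it follows that
\begin{equation}\label{eq:increments}
 \E\big[\Delta_k^2\1_{\{|\Delta_k|\le Ku\}}\mid\F_{k-1}\big]\ge s_k^2/2
 \qquad\text{and}\qquad \E\big[|\Delta_k|^3\mid\F_{k-1}\big]\le\sqrt\kappa\,us_k^2.
\end{equation}
Define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''=2\cdot\1_{[0,(K+1)u]}$. Taylor's formula and \eqref{eq:increments} give $\E[\varphi(W_k)-\varphi(W_{k-1})\mid\F_{k-1}]\ge s_k^2/2$ on $\{\tau\ge k\}$. Since $\varphi(x)\le2(K+1)ux$, we get $\E[\sum_{k\le\tau\wedge n}s_k^2]\le4(K+1)u$, which proves the first claim.

If $W_\tau>2u$, then $\Delta_\tau>W_\tau/2$. Thus $W_{\tau\wedge n}^3\le2uW_{\tau\wedge n}^2+8\sum_{k\le\tau\wedge n}|\Delta_k|^3$, and the second claim follows from the first and \eqref{eq:increments}.
\end{proof}

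We use two versions of the entropy of $W_n$,
\[
 D_n:=\E[W_n\log W_n]=\Q[\log W_n]\qquad\text{and}\qquad R_n:=\E[W_n\log(e+W_n)].
\]
They satisfy $0\le D_n\le R_n\le D_n+e$. By convexity, $R_n$ is non-decreasing in $n$ and at least $1$.

\begin{lemma}\label{lem:moment}
For every $\beta_+<\infty$, there exists $c_0\in(0,1/4]$ such that the following holds for all $\beta\le\beta_+$ and $n\in\N$.
\begin{enumerate}
\item[(i)] If $0\le1-1/p\le c_0/R_n$, then $\|W_n\|_p\le6$.
\item[(ii)] If $1\le\log u\le c_0R_n$, then $\Q(\tau(u)\le n)>1/2$.
\item[(iii)] Weak disorder holds if and only if $\sup_kR_k<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $u\ge e$ satisfies
\begin{equation}\label{eq:half}
 \Q(\tau\le n)=\E[W_\tau;\tau\le n]\le1/2.
\end{equation}
Let $p:=1+c/\log u$, where $c=c(C_1)\le1$ is so small that $(2C_1u)^{p-1}\le3/2$. On $\{\tau=k\}$, the ratio $W_n/W_k$ is a convex combination, with $\F_k$-measurable weights, of copies of $W_{n-k}$ that are independent of $\F_k$. As in \cite{J22,FJ23}, Jensen's inequality therefore gives
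\[
 \E[W_n^p]\le u^{p-1}+\E[W_\tau^p;\tau\le n]\,\E[W_n^p].
\]
By H\"older's inequality and Lemma~\ref{lem:overshoot}, $\E[W_\tau^p;\tau\le n]\le(1/2)^{2-p}(C_1u)^{p-1}\le3/4$. Hence \eqref{eq:half} implies $\E[W_n^p]\le6$.

For \textbf{part (i)}, optional stopping yields $R_n\ge\Q(\tau\le n)\log u$, so \eqref{eq:half} holds with $u=e^{2R_n}$. The corresponding $p$ satisfies $1-1/p\ge c/(4R_n)$.

For \textbf{part (ii)}, we apply Jensen's inequality under $\Q$ to get $D_n\le(p-1)^{-1}\log\E[W_n^p]$. So \eqref{eq:half} implies $R_n\le C\log u$, and it suffices to take $c_0<1/C$.

For \textbf{part (iii)}, boundedness of $(R_k)$ gives uniform integrability. If $R_k\to\infty$, then by (ii), for every $u\ge e$ there exists $k$ with $\E[W_k;\tau\le k]>1/2$. Since $\P(\tau\le k)\le1/u$, uniform integrability fails.
\end{proof}

Next we show that, with probability bounded from below, the polymer is localized on the spine at time $\tau$. The quadratic functional in the proof is adapted from \cite{CH06}; related localization estimates are central in \cite{JL24,JL25}.

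\begin{lemma}\label{lem:peak}
For every $\beta>\beta_2$, there exist $c>0$ and $R^*<\infty$ such that, whenever $R_n\ge R^*$,
\[
 \Q\Big(\max_{k\le2n}S(0,k)\ge cR_n\Big)\ge c.
\]
\end{lemma}

\begin{proof}
Choose $M$ such that $g:=\sum_{j=1}^M|p_j(o,\cdot)|_2^2>\sigma^{-2}$ and let $J(v):=\sum_{j=1}^M|vP^j|_2^2$. Then
\[
 \E[J(v_k)\mid\F_{k-1}]=\sum_{j=1}^M|v_{k-1}P^{j+1}|_2^2+gs_k^2\ge J(v_{k-1})+(g-\sigma^{-2})s_k^2.
\]
Let $u:=e^{c_0R_n}$. By taking $R^*$ large, we can assume that $u$ and $n$ are as large as we like. For $m\ge n$, Lemma~\ref{lem:moment}(ii) gives $\E[W_{\tau\wedge m}^2]\ge u/2$. Since $J(v)\le M|vP|_2^2\le M|v|_2^2$, we obtain
\[
 (g-\sigma^{-2})\Big(\frac u2-1\Big)\le\E[J(v_{\tau\wedge m})]
 \le M\E\big[|v_\tau|_2^2;\tau\le m\big]+M\sigma^{-2}\E\big[s_{m+1}^2;\tau>m\big].
\]
By Lemma~\ref{lem:overshoot}, the sum over $m$ of the last expectation is at most $C_1u$. It is therefore at most $C_1u/n$ for some $m\in[n,2n]$, and hence
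\[
 \Q\big[e^{S(0,\tau)};\tau\le2n\big]=\E\big[|v_\tau|_2^2;\tau\le2n\big]\ge cu.
\]
On the other hand, $\Q[e^{2S(0,\tau)};\tau\le2n]\le\E[W_{\tau\wedge2n}^3]\le C_1u^2$. By the Paley--Zygmund inequality, the event $\{\tau\le2n,\ S(0,\tau)\ge\log(cu/2)\}$ has $\Q$-probability at least $c^2/(4C_1)$.
\end{proof}

\section{Entropy estimates}
\label{sec:entropy}

The goal of this section is Proposition~\ref{prop:star}, which extracts two estimates from \eqref{eq:star}. We start with the dependence of the entropy on $\beta$. For a Gaussian environment, the next lemma reflects the fact that mutual information is concave in the signal-to-noise ratio, see \cite{GSV05}.

\begin{lemma}\label{lem:convex}
For $0<\beta_1<\beta_+$, there exists $C$ with the following property. Let $\nu$ be a probability measure on $V^n$, let $Y:=\sum_\gamma\nu(\gamma)\prod_{k=1}^n\eta_{k,\gamma_k}$ and $D_\nu(\beta):=\E[Y\log Y]$. Then, for all $0\le\beta_0\le\beta\le\beta_1$,
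\[
 0\le D_\nu(\beta)-D_\nu(\beta_0)\le C(\beta-\beta_0)\big(D_\nu(\beta_+)-D_\nu(\beta_1)\big).
\]
The constant $C$ does not depend on $n$ or $\nu$.
\end{lemma}

\begin{proof}
By approximating $Y$ in $L^2$, we may assume that $\nu$ has finite support. For a space-time point $z$, write $Y=F_z+G_z\eta_z$, where $F_z,G_z\ge0$ do not depend on $\omega_z$, and let $q_z:=G_z/(F_z+G_z)$. Since $\partial_\beta\eta=(\omega-\lambda'(\beta))\eta$ has mean zero,
\[
 D_\nu'(\beta)=\sum_z\E[G_z\,g_\beta(q_z)],\qquad\text{where}\quad
 g_\beta(q):=\E\big[\eta(\omega-\lambda'(\beta))\log(1-q+q\eta)\big].
\]
With an independent copy $(\omega',\eta')$ of $(\omega,\eta)$, we have
\[
 g_\beta(q)=\E\Big[\eta\eta'(\omega-\omega')\int_{\eta'}^{\eta}\frac{q\,\mathrm dt}{1-q+qt};\ \omega>\omega'\Big].
\]
The denominator lies between $1\wedge\eta'$ and $1\vee\eta$. Hence, for all $q\in[0,1]$, we have $0\le g_\beta(q)\le Cq$ if $\beta\in[0,\beta_1]$, and $g_\beta(q)\ge cq$ if $\beta\in[\beta_1,\beta_+]$.

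Let $I(\beta):=\sum_z\E[G_z^2/(F_z+G_z)]$. The function $(x,y)\mapsto y^2/(x+y)$ is convex, and $(F_z,G_z)$ is affine in each weight, so $I$ is non-decreasing. Thus $0\le D_\nu'\le CI(\beta_1)$ on $[0,\beta_1]$ and $D_\nu'\ge cI(\beta_1)$ on $[\beta_1,\beta_+]$. Integrating these bounds proves the lemma.
\end{proof}

The next lemma concerns only the walk. It lets us use entropy in place of volume in union bounds, and its proof follows the classical maximal inequalities of Ottaviani and Hoffmann-J{\o}rgensen. Let $\Hb(n):=H(n)+\log(n+1)$.

\begin{lemma}\label{lem:cover}
There exists $C$ such that, for all $n,r\ge1$, there is a set $A(n,r)\subseteq V$ with
\[
 \log\#A(n,r)\le Cr^2\Hb(n)\qquad\text{and}\qquad
 \mathbf P\big(X_k\in A(n,r)\text{ for all }k\le n\big)\ge1-2\cdot9^{-r}.
\]
Moreover, there is a probability measure $\pi_n$ on $V$ such that $\mathbf E[(\log\pi_n(X_n))^2]\le C\Hb(n)^2$.
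\end{lemma}

\begin{proof}
Let $E(x):=\{y\colon p_k(x,y)\ge e^{-10\Hb(n)}\text{ for some }0\le k\le n\}$. By Markov's inequality, $\mathbf P_x(X_k\in E(x))\ge9/10$ for every $k\le n$. We have $\#E(x)\le e^{11\Hb(n)}$ and, since $P$ is doubly stochastic, each $y$ lies in $E(x)$ for at most $e^{11\Hb(n)}$ points $x$. Therefore
\[
 N(x):=\{x'\colon E(x)\cap E(x')\ne\emptyset\}
\]
contains $x$ and has at most $e^{22\Hb(n)}$ elements.

Let $T$ be the exit time from $N(X_0)$. On $\{T\le n\}$, with conditional probability at least $9/10$ we have $X_n\in E(X_T)$, and then $X_n\notin E(X_0)$. Hence $\mathbf P(T\le n)\le1/9$. Now restart at $X_T$, wait for the exit from $N(X_T)$, and so on. The probability of seeing $r$ exits by time $n$ is at most $9^{-r}$.

Define $\eps$ by $n\eps^{1-\alpha}\sum_yP(o,y)^\alpha=9^{-r}$. Then the probability that one of the first $n$ steps has $P(X_{k-1},X_k)<\eps$ is also at most $9^{-r}$. Outside these two events, the path stays in a deterministic set of size at most $r(e^{22\Hb(n)}/\eps)^r$, which proves the first claim.

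For the second claim, let $\pi_n$ be the mixture of the uniform distributions on $A(n,r)$ with weights $2^{-r}$. Then $-\log\pi_n\le Cr^2\Hb(n)$ on $A(n,r)$, and the bound follows from the first claim.
\end{proof}

Under $\Q$, the conditional law of $X_n$ given $\F_n$ is $v_n/W_n$. By Gibbs' inequality, every $\F_n$-measurable sub-probability measure $\pi$ on $V$ therefore satisfies
\begin{equation}\label{eq:gibbs}
 D_n-\Q[S(0,n)]=\Q\Big[-\log\frac{v_n(X_n)}{W_n}\Big]\le\Q[-\log\pi(X_n)].
\end{equation}

\begin{proposition}\label{prop:star}
Assume that \eqref{eq:star} holds at $\beta_+\in(0,\infty)$.
\begin{enumerate}
\item[(i)] For every $\beta_1\in(0,\beta_+)$, there exists $c_1>0$ such that, for all $\beta\le\beta_1$,
\begin{equation}\label{eq:drift}
 \Q[S(0,n)]\le-c_1H(n)\quad\text{for all }n\in\N.
\end{equation}
\item[(ii)] If $\beta_+>\beta_2$, then there exists $C$ such that, at $\beta=\beta_+$,
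\begin{equation}\label{eq:sum}
 \sum_{i=0}^jR_{2^i}\le C\Hb(2^j)\quad\text{for all }j\ge0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Part (i)}: Let $\nu_y$ be the law of $(X_1,\dots,X_n)$ given $X_n=y$. Then
\begin{equation}\label{eq:bridge}
 \Q[S(0,n)]=-H(n)+\sum_yp_n(o,y)D_{\nu_y}(\beta).
\end{equation}
By \eqref{eq:star}, the sum is at most $H(n)$ at $\beta_+$. Lemma~\ref{lem:convex} with $\beta_0=0$ gives $D_\nu(\beta)\le C(D_\nu(\beta_+)-D_\nu(\beta))$ for $\beta\le\beta_1$. In other words, $D_\nu(\beta)\le(1-c_1)D_\nu(\beta_+)$ with $c_1=1/(1+C)$, and \eqref{eq:drift} follows.

\smallskip\textbf{Part (ii)} is a multi-scale version of the search for a favorable stretch of the spine in \cite{JL24,JL25}. Let $M_n:=\max_{0\le i\le k\le n}S(i,k)\ge0$, and let $b(n)$ be the largest number with $\Q(M_n\ge b(n))\ge1/2$. The function $b$ is non-negative and non-decreasing.

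We first bound $b$ from below. Suppose that $R_n\ge R^*$. Applying Lemma~\ref{lem:peak} after the stopping time $\inf\{k\colon M_k\ge b(n)\}$ and using the superadditivity of $S$, we find that
\[
 \Q(M_{3n}\ge b(n)+cR_n)\ge c/2.
\]
Consecutive time windows of length $3n$ are independent. Hence there exists $q\in\N$, not depending on $n$, such that $b(2^qn)\ge b(n)+cR_n$. It follows that $b(2^qn)\ge b(n)+c(R_n-R^*)$ for every $n$. Summing over $n=2^i$ gives
\begin{equation}\label{eq:blower}
 \sum_{i=0}^jR_{2^i}\le(j+1)R^*+\frac qc\,b(2^{j+q}).
\end{equation}

To bound $b$ from above, let $\mathcal A\in\F_n$ be the event that $\sum_yZ_{i,k}(x,y)\ge e^{b(n)}$ for some $0\le i\le k\le n$ and $x\in A(n,1)$. Lemma~\ref{lem:cover} and Doob's inequality give
\[
 \Q(\mathcal A)\ge\frac12-\frac29\ge\frac14\qquad\text{and}\qquad
 \P(\mathcal A)\le(n+1)\,\#A(n,1)\,e^{-b(n)}\le e^{C\Hb(n)-b(n)}.
\]
Since $D_n$ is the relative entropy of $\Q$ with respect to $\P$ on $\F_n$, we have $D_n\ge\Q(\mathcal A)\log(1/\P(\mathcal A))-\log2$. On the other hand, \eqref{eq:star} and \eqref{eq:gibbs} with $\pi=p_n(o,\cdot)$ give $D_n\le H(n)$. Thus $b(n)\le C\Hb(n)$. As $\Hb$ is subadditive, \eqref{eq:sum} now follows from \eqref{eq:blower}.
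\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

The main step is a converse to Proposition~\ref{prop:star}: if \eqref{eq:drift} holds, and \eqref{eq:sum} holds with a sufficiently \emph{small} constant, then disorder is weak. The small constant will be provided by Lemma~\ref{lem:convex}.

For this step we assume \eqref{eq:MT}, and we use the reversed walk $\check P(x,y):=P(y,x)$ alongside the original one. Quantities attached to it carry a check. Since $Z_{0,n}(x,y)$ has the same law as $\check Z_{0,n}(y,x)$, it follows from \eqref{eq:MT} that $\check P$ satisfies Condition~\ref{cond:1}, and that $H(n)$, $\beta_2$ and $\Q[S(0,n)]$ are the same for both walks. We define
\[
 \rho_j:=R_{2^j}+\check R_{2^j},\qquad B_j:=\sum_{i=0}^j\rho_i,\qquad\ell_j:=B_j/\rho_j\in[1,j+1].
\]

\begin{proposition}\label{prop:criterion}
Assume \eqref{eq:MT} and $H(n)/\log n\to\infty$. For all $\beta_+<\infty$ and $c_1>0$, there exists $\eps>0$ such that the following holds. If $\beta\le\beta_+$ satisfies \eqref{eq:drift} and
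\begin{equation}\label{eq:small}
 B_j\le\eps H(2^j)\quad\text{for all large }j,
\end{equation}
then weak disorder holds at $\beta$ for both $P$ and $\check P$.
\end{proposition}

We postpone the proof to the end of this section.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the fractional moment bound of \cite{CV06}. By \eqref{eq:renyi}, the function $\psi(t):=\sum_y\E[W_{n,y}^t]$ is finite on $[\alpha,1]$. It satisfies $\psi(1)=1$, and its left derivative at $1$ is $\Q[S(0,n)]$. If \eqref{eq:star} fails, we can thus find $n$ and $t<1$ with $\psi(t)<1$. Decomposing according to $X_n,X_{2n},\dots,X_{kn}$ and using the subadditivity of $x\mapsto x^t$, we get $\E[W_{kn}^t]\le\psi(t)^k$. Since $\E[W_m^t]$ is non-increasing in $m$, it decays exponentially, and very strong disorder follows from the Borel--Cantelli lemma.

In particular, \eqref{eq:star} holds for $\beta<\beta_c$. It remains to show that it fails for $\beta>\beta_c$. Suppose to the contrary that it holds at some $\beta_+>\beta_c\ge\beta_2$. By Condition~\ref{cond:1}, one of the following cases applies.

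\smallskip\textbf{Case 1}: $\liminf_nH(n)/\log n<\infty$. Then $\Hb(2^j)\le Cj$ for infinitely many $j$. Since $R_n$ is non-decreasing, \eqref{eq:sum} forces it to be bounded at $\beta_+$. By Lemma~\ref{lem:moment}(iii), this contradicts $\beta_+>\beta_c$.

\smallskip\textbf{Case 2}: $\inf_nH(n)/n>0$. Fix $\beta\in(\beta_c,\beta_+)$. The array $S$ is superadditive and integrable, its law is invariant under time shifts, and $(S(kn,(k+1)n))_{k\ge0}$ is i.i.d.\ for each $n$. By the subadditive ergodic theorem \cite{L85}, $S(0,n)/n$ converges $\Q$-almost surely to $\lim_n\Q[S(0,n)]/n$, which is negative by \eqref{eq:drift}. So $\sup_nS(0,n)<\infty$ almost surely. But $R_n\to\infty$ because $\beta>\beta_c$, and then Lemma~\ref{lem:peak} gives $\Q(\sup_nS(0,n)=\infty)>0$, a contradiction.

\smallskip\textbf{Case 3}: \eqref{eq:MT} holds and $H(n)/\log n\to\infty$. Let $\beta_*:=\beta_c\wedge\check\beta_c$ and fix $\beta_1\in(\beta_*,\beta_+)$. Let $c_1$ be given by Proposition~\ref{prop:star}(i) and $\eps$ by Proposition~\ref{prop:criterion}. For $0<\delta<\beta_1-\beta_*$, set $\beta:=\beta_*+\delta$ and $\beta_0:=(\beta_*-\delta)\vee0$.

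Both walks are in weak disorder at $\beta_0$, so $\rho_j(\beta_0)$ is bounded. Lemma~\ref{lem:convex} then yields
\[
 \rho_j(\beta)\le C_\delta+C\delta\rho_j(\beta_+),
\]
where $C$ does not depend on $\delta$. Applying \eqref{eq:sum} to both walks, we obtain
\[
 B_j(\beta)\le C_\delta(j+1)+C\delta\Hb(2^j).
\]
Since $j=o(H(2^j))$, this implies \eqref{eq:small} if $\delta$ is small enough. Hence both walks are in weak disorder at $\beta>\beta_*$, which is again a contradiction.
\end{proof}

We now prepare the proof of Proposition~\ref{prop:criterion}. Let $\beta\le\beta_+$, and define the exponents
\[
 \theta_j:=\frac{c_0}{2\rho_j}\qquad\text{and}\qquad q_j:=\frac1{1-\theta_j}.
\]
Since $1-1/(2q_j-1)\le2\theta_j$, Lemma~\ref{lem:moment}(i) shows that
\begin{equation}\label{eq:six}
 \|W_n\|_p\le6\quad\text{and}\quad\|\check W_n\|_p\le6\qquad\text{for }n\le2^j\text{ and }1\le p\le2q_j-1.
\end{equation}
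Note that $2q_j-1\le2$.

Next, let $U(y):=\sum_xZ_{0,n}(x,y)$. This variable is distributed as the product of $\check W_{n-1}$ and an independent copy of $\eta$. By Jensen's inequality, $|vZ_{0,n}(y)|^p\le U(y)^{p-1}\sum_x|v(x)|^pZ_{0,n}(x,y)$, and by \eqref{eq:MT}, $\sum_y\E[Z_{0,n}(x,y)U(y)^{p-1}]=\E[U(o)^p]$. Thus, for all $p\ge1$ and deterministic $v\in\ell^1(V)$,
\begin{equation}\label{eq:lp}
 \E\big[|vZ_{0,n}|_p^p\big]\le\E[\eta^p]\,\E[\check W_n^p]\,|v|_p^p.
\end{equation}
For $n\le2^j$ and $p=q_j$, the right-hand side is at most $C_2^p|v|_p^p$, where $C_2$ is uniform in $j$ and $\beta\le\beta_+$.

\smallskip The first of the two lemmas below bounds the fluctuation produced in $2^j$ steps by the $\ell^{q_j}$-norm of the initial profile. The second shows that this norm is small for the profile at time $2^j$.

\begin{lemma}\label{lem:operator}
Assume \eqref{eq:MT}, and let $T_jv:=\sum_y(vZ_{0,2^j})(y)-\sum_yv(y)$ for $v\in\ell^1(V)$. There exists $C_3$, uniform in $j$ and $\beta\le\beta_+$, such that
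\[
 \|T_jv\|_{q_j}\le2e^{C_3\ell_j}|v|_{q_j}.
\]
\end{lemma}

\begin{proof}
We may assume $\beta>0$. Let $N_j(\theta)$ be the norm of $T_j$ from complex $\ell^p$ to $L^p$, where $p=1/(1-\theta)$. Since $N_j(0)\le2$, the Riesz--Thorin theorem implies that
\[
 f_j(\theta):=\theta^{-1}\log\big(N_j(\theta)/2\big)
\]
is non-decreasing in $\theta\in(0,1/2]$. As $N_0(1/2)\le\sigma$, we have $f_0(\theta_0)\le C$.

Let $T_j'$ be the copy of $T_j$ built from the environment at times in $(2^j,2^{j+1}]$. Then $T_{j+1}v=T_jv+T_j'(vZ_{0,2^j})$, and \eqref{eq:lp} gives $N_{j+1}(\theta_j)\le(1+C_2)N_j(\theta_j)$. Since $\theta_{j+1}\le\theta_j$,
\[
 f_{j+1}(\theta_{j+1})\le f_{j+1}(\theta_j)\le f_j(\theta_j)+C\rho_j.
\]
Hence $f_j(\theta_j)\le CB_j$. This is the claim, because $\theta_jB_j=c_0\ell_j/2$.
\end{proof}

\begin{lemma}\label{lem:profile}
In the setting of Proposition~\ref{prop:criterion}, there exist $c_4,C_4>0$, uniform in $\beta\le\beta_+$, with the following property. For every $K\ge1$ there exists $\eps>0$, also uniform in $\beta$, such that \eqref{eq:drift} and \eqref{eq:small} imply
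\[
 \E\big[|v_{2^j}|_{q_j}^{q_j}\big]^{1/q_j}\le C_4e^{-c_4K\ell_j}\quad\text{for all large }j.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1}: We show that the position of the spine cannot be guessed reliably from the environment. Let $k$ be so large that $\Hb(k)\le2H(k)$ and $c_1H(k)\ge4\log2$. Let $A\subseteq V$ be an $\F_k$-measurable set with $\#A\le e^{c_1H(k)/2}$. We apply \eqref{eq:gibbs} to $\pi:=\frac12e^{-c_1H(k)/2}\1_A+\frac12\pi_k$, with $\pi_k$ from Lemma~\ref{lem:cover}. By \eqref{eq:drift} and the Cauchy--Schwarz inequality,
\[
 c_1H(k)\le\log2+\tfrac12c_1H(k)+CH(k)\,\Q(X_k\notin A)^{1/2}.
\]
Thus there exists $c_2\in(0,1)$, depending only on $c_1$ and $P$, such that
\begin{equation}\label{eq:list}
 \Q(X_k\in A)\le1-c_2.
\end{equation}

\smallskip\textbf{Step 2}: We choose the parameters. Write $m=2^j$, $p=q_j$, $\theta=\theta_j$ and $\ell=\ell_j$. Let $L=2^r$ be the power of two in $[K\ell,2K\ell)$, and set $k:=m/L$ and $b:=KB_j$. Since $\ell\le j+1$, we have $k\to\infty$ as $j\to\infty$. We claim that, if $\eps$ is small in terms of $K$ and $c_1$, then for all large $j$
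\begin{equation}\label{eq:room}
 3b\le c_1H(k)/2.
\end{equation}
Choose $\ell^*=\ell^*(K)$ such that $\log_2(2Kx)\le x/2$ for $x\ge\ell^*$. If $\ell\ge\ell^*$, then $B_{j-r}\ge B_j-r\rho_j\ge B_j/2$, so that $H(k)\ge B_j/(2\eps)$ by \eqref{eq:small}. If $\ell<\ell^*$, then $H(k)\ge H(m)/L\ge B_j/(2K\ell^*\eps)$ by subadditivity. In both cases \eqref{eq:room} follows.

\smallskip\textbf{Step 3}: We bound $\Q(S(0,m)\ge-b)$. Define
\[
 A':=\{y\colon v_m(y)\ge e^{-b}\}\qquad\text{and}\qquad A_i:=\{y\colon v_{ik}(y)\ge e^{-2b}\},\quad1\le i\le L.
\]
The event in question is $\{X_m\in A'\}$, and $\E[\#A']\le e^b$. Let $v:=v_{ik}\1_{V\setminus A_i}$, so that $\E[|v|_p^p]\le e^{-2b(p-1)}$. By H\"older's inequality, in both $\omega$ and $y$, and by \eqref{eq:lp},
\begin{equation}\label{eq:dip}
\begin{split}
 \Q(X_{ik}\notin A_i,X_m\in A')&=\E\Big[\sum_{y\in A'}(vZ_{ik,m})(y)\Big]\\
 &\le\E\big[|vZ_{ik,m}|_p^p\big]^{1/p}\,\E[\#A']^\theta\le C_2e^{-\theta b}.
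\end{split}
\end{equation}
Since $\#A_i\le e^{2b}W_{ik}$, the inequalities of H\"older and Doob together with \eqref{eq:six} give
\begin{equation}\label{eq:large}
 \Q\big(\#A_i>e^{3b}\text{ for some }i\le L\big)\le\E\Big[W_m;\max_{n\le m}W_n>e^b\Big]\le6e^{-\theta b}.
\end{equation}
Finally, given $\G_{(i-1)k}$, the set $A_i$ is a function of the environment at times in $((i-1)k,ik]$. By transitivity, \eqref{eq:list} and \eqref{eq:room}, the event $\{X_{ik}\in A_i,\#A_i\le e^{3b}\}$ has conditional probability at most $1-c_2$. Combining this with \eqref{eq:dip} and \eqref{eq:large}, we arrive at
\[
 \Q(S(0,m)\ge-b)\le(1-c_2)^L+(C_2L+6)e^{-\theta b}\le Ce^{-cK\ell}.
\]
Here we have used $\theta b=c_0K\ell/2$, and $c,C$ do not depend on $K$.

\smallskip\textbf{Step 4}: Since $e^{S(0,m)}\le W_m$, the Cauchy--Schwarz inequality and \eqref{eq:six} yield
\[
 \E\big[|v_m|_p^p\big]=\Q\big[e^{(p-1)S(0,m)}\big]
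 \le e^{-\theta b}+\E[W_m^{2p-1}]^{1/2}\,\Q(S(0,m)\ge-b)^{1/2}\le Ce^{-cK\ell}.
\]
As $p\le2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Let $K\ge1$, to be fixed below, and take $\eps$ from Lemma~\ref{lem:profile}. Write $m=2^j$ and $p=q_j$. Since $W_{2m}-W_m=T_j'v_m$, the two lemmas give, for large $j$,
\[
 \|W_{2m}-W_m\|_p\le2C_4e^{(C_3-c_4K)\ell_j}.
\]
The function $\varphi(x):=x\log(e+x)$ is convex and satisfies
\[
 0\le\varphi'(x)\le2\log(e+x)\le2\theta_j^{-1}(e+x)^{p-1}.
\]
Moreover, $\|W_{2m}\|_p\le\|W_m\|_p^2\le36$ by Jensen's inequality. Hence H\"older's inequality gives
\[
 R_{2m}-R_m\le\E\big[\varphi'(W_{2m})(W_{2m}-W_m)\big]\le C\rho_j\|W_{2m}-W_m\|_p.
\]
The same bounds hold for the reversed walk. Since $\ell_j\ge1$, we can now fix $K$, independently of $\beta$, such that
\begin{equation}\label{eq:recursion}
 \rho_{j+1}\le\rho_j(1+e^{-\ell_j})\quad\text{for all large }j.
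\end{equation}
For such $j$,
\[
 \ell_{j+1}=1+\ell_j\frac{\rho_j}{\rho_{j+1}}\ge1+\ell_j-\ell_je^{-\ell_j}\ge\ell_j+\frac12.
\]
Thus $\sum_je^{-\ell_j}<\infty$, and \eqref{eq:recursion} shows that $(\rho_j)$ is bounded. We conclude by Lemma~\ref{lem:moment}(iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:crit}}
\label{sec:crit}

\textbf{Part (i)}: We know that \eqref{eq:star} holds for $\beta<\beta_c$. The functions $D_{\nu_y}$ in \eqref{eq:bridge} are non-negative and continuous, so by Fatou's lemma \eqref{eq:star} also holds at $\beta_c$. We can therefore apply \eqref{eq:sum} with $\beta_+=\beta_c$, and as in Case~1 above it shows that $(R_n)$ is bounded.

\smallskip\textbf{Part (ii)}: We assume weak disorder at $\beta_c$ and show that it persists slightly above $\beta_c$, which is impossible. We do so by averaging out a time slice of the environment, a device taken from \cite{J23,JL26}. Note that $\beta_c\ge\beta_2>0$.

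By Lemma~\ref{lem:moment}, there exists $p\in(1,2)$ such that $\sup_n\|W_n\|_p\le6$ at $\beta_c$. Let
\[
 w_n:=\E[W_n^p]\qquad\text{and}\qquad a_n:=\E\big[|v_n|_p^p\big].
\]
We claim that there exists $C$ such that, for all $\beta\le\beta_c+1$ and all $k,g\ge1$ with $k+g\le n$,
\begin{align}
 w_{n+1}&\le w_n+Ca_n,\label{eq:w}\\
 a_n&\le Cw_n^2g^{-4}+C\sum_{i=k+1}^{k+g}a_{i-1}a_{n-i}.\label{eq:a}
\end{align}
We use the inequality of von Bahr and Esseen \cite{vBE65}: a martingale $(Y_i)$ satisfies $\E|Y_N|^p\le\E|Y_0|^p+2\sum_{i=1}^N\E|Y_i-Y_{i-1}|^p$. Revealing the weights at time $n+1$ one by one gives \eqref{eq:w}.

For \eqref{eq:a}, let $v':=v_kP^gZ_{k+g,n}$. We have $|v_kP^g|_p^p\le W_k^p\sup_yp_g(o,y)^{p-1}\le CW_k^pg^{-4}$. Since $\check P=P$, \eqref{eq:lp} gives $\E[|v'|_p^p]\le Cw_n^2g^{-4}$. Furthermore,
\[
 v_n(y)-v'(y)=\sum_{i=k+1}^{k+g}\sum_x(v_{i-1}P)(x)\,(\eta_{i,x}-1)\,(P^{k+g-i}Z_{k+g,n})(x,y).
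\]
Given the environment outside the time interval $(k,k+g]$, the summands are martingale differences. The three factors are independent, and the last one is a conditional expectation of $Z_{i,n}(x,y)$. Applying the same inequality and summing over $y$, we get $\E[|v_n-v'|_p^p]\le C\sum_ia_{i-1}a_{n-i}$. This proves \eqref{eq:a}.

\smallskip Next we show that $a_n=O(n^{-4})$ at $\beta_c$. Almost surely, $\tau(u)=\infty$ for some integer $u$, so Lemma~\ref{lem:overshoot} implies $\sum_ks_k^2<\infty$. Hence $|v_nP|_p^p\le W_n|v_nP|_2^{p-1}\to0$. This sequence is dominated by $\sup_nW_n^p$, which is integrable by Doob's inequality. Thus $a_{n+1}=\E[\eta^p]\E[|v_nP|_p^p]\to0$.

Let $\bar a_k:=\sup_{n\ge k}a_n$. Using \eqref{eq:a} with $n\ge3k$ and $g=k\wedge\lceil\bar a_k^{-1/2}\rceil$, we obtain for large $k$ that
\[
 \bar a_{3k}\le Ck^{-4}+C\bar a_k^{3/2}\le Ck^{-4}+3^{-5}\bar a_k.
\]
Iterating this bound along powers of $3$ gives $\bar a_k=O(k^{-4})$.

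\smallskip Now fix a large $n_0$. By continuity in $\beta$, there exists $\beta\in(\beta_c,\beta_c+1)$ at which $w_{n_0}\le37$ and $a_n\le n^{-2}$ for $n_0\le n\le5n_0$. Let $n>5n_0$ and suppose that $a_i\le i^{-2}$ for $n_0\le i<n$. Then $w_n\le38$ by \eqref{eq:w}, and \eqref{eq:a} with $k=g=\lfloor n/3\rfloor$ gives $a_n\le Cn^{-3}\le n^{-2}$, provided that $n_0$ was chosen large enough. By induction, $(W_n)$ is bounded in $L^p$ at $\beta>\beta_c$. This contradiction completes the proof.\qed

\section{Discussion on Condition~\ref{cond:1}}
\label{sec:cond}

The tail assumption \eqref{eq:renyi} cannot simply be dropped. There are very heavy-tailed walks on $\Z$ with $\beta_c<\infty=\bar\beta_c$, see \cite{V23,JL25}. The following proposition shows that Condition~\ref{cond:1} holds in the settings announced in Section~\ref{sec:result}.

\begin{proposition}\label{prop:examples}
Condition~\ref{cond:1} holds for each of the following.
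\begin{enumerate}
\item[(i)] The walk $P(x,y)=\mu(x^{-1}y)$ on a countable group, if $\sum_x\mu(x)^\alpha<\infty$ for some $\alpha\in(0,1)$.
\item[(ii)] A random walk on $\Z^d$ with $\mathbf E[|X_1|^\delta]<\infty$ for some $\delta>0$.
\item[(iii)] The simple random walk on a connected, locally finite, vertex-transitive graph.
\end{enumerate}
\end{proposition}

\begin{proof}
In \textbf{part (i)}, $P$ is doubly stochastic, and we let the group act on itself by left multiplication. An invariant $F$ satisfies $F(o,y)=F(y^{-1},o)$, where $o$ is the identity, and \eqref{eq:MT} follows.

For \textbf{part (ii)}, H\"older's inequality bounds the sum of $\mu(x)^\alpha$ over $2^k\le|x|<2^{k+1}$ by $C2^{kd(1-\alpha)-k\delta\alpha}$. This is summable in $k$ if $\alpha$ is close to $1$, so part (i) applies.

In \textbf{part (iii)}, $P$ is symmetric and \eqref{eq:renyi} is trivial. Let $\Gamma$ be the automorphism group. If it is unimodular, then \eqref{eq:MT} holds, see \cite[Chapter~8]{LP16}. Otherwise the graph is non-amenable by \cite{SW90}. Then $\sup_yp_n(o,y)\le r^n$ for some $r<1$, see \cite[Chapter~6]{LP16}, and hence $H(n)\ge n\log(1/r)$.
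\end{proof}

For the simple random walk on a transitive graph, the three cases of Section~\ref{sec:proof} appear as follows.
\begin{itemize}
\item If the growth is polynomial, as for $\Z^d$ or the discrete Heisenberg group, then $H(n)=O(\log n)$. This is Case~1, where our argument is essentially that of \cite{JL24,JL25}. We do not address the assumption $\beta_c>\beta_2$ of Theorem~\ref{thm:crit}(i), which is known for $\Z^d$ with $d\ge3$, see \cite{JL25} and the references there.
\item Non-amenable graphs, such as regular trees of degree at least three and hyperbolic tilings, belong to Case~2.
\item On the lamplighter group over $\Z$, and on groups of intermediate growth, $H(n)$ is sublinear but grows faster than $\log n$. Only Case~3 covers these graphs.
\end{itemize}
Finally, by the theorems of Gromov, Trofimov and Varopoulos, see \cite{W00}, $\sup_yp_n(o,y)$ decays faster than any power of $n$ on every transitive graph whose growth is not polynomial. Theorem~\ref{thm:crit}(ii) therefore applies to all such graphs that are unimodular, and in particular to all such Cayley graphs.

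\end{document}
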